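\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\proof}{\noindent{\sc Proof.}\quad}
\newcommand{\proofof}[1]{\noindent{\sc Proof} of Theorem \ref{#1}.\quad}
\newcommand{\qed}{\hfill$\Box$\vskip.2cm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\io}{\int_\Omega}
\newcommand{\pO}{\partial\Omega}
\newcommand{\bom}{\overline\Omega}
\newcommand{\tm}{T_{max}}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}
\title{Fluid singularities at Leray's rate driven by chemotactic collapse in a Keller-Segel-Navier-Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We consider the fully parabolic Keller-Segel-(Navier-)Stokes system
\[
\left\{\begin{array}{rcl}
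n_t+u\cdot\nabla n&=&\Delta n-\chi\nabla\cdot\big(n(1+n)^{-1/3}\nabla c\big),\\[1mm]
\eps c_t+u\cdot\nabla c&=&\Delta c-c+n,\\[1mm]
u_t+\kappa(u\cdot\nabla)u&=&\Delta u+\nabla P+ng,\qquad\nabla\cdot u=0,
\end{array}\right.
\]
in an arbitrary smoothly bounded domain of $\R^3$. The exponent $\frac13$ is the borderline value above which all solutions of the Stokes version are known to be bounded.

We show that for every $\eps>0$ and every sufficiently weak gravity $g\ne0$, an open set of initial data leads to blow-up at a finite time $T$. A positive amount of mass collapses to a point, and the fluid becomes singular at the self-similar rate of Leray:
\[
\|u(\cdot,t)\|_{L^p}\asymp(T-t)^{-\frac12+\frac3{2p}}\quad(3<p\le\infty),\qquad
\|u(\cdot,t)\|_{L^3}^3\asymp|\ln(T-t)|.
\]
The velocity thus leaves every Ladyzhenskaya-Prodi-Serrin class, although it may be at rest initially and is driven only by the weight of the cells. The estimates are uniform as $\eps\searrow0$. In convex domains the singularity therefore survives the fast signal diffusion limit, and the blow-up times converge. Finally, for arbitrary data and any $g\neq0$, the density cannot become unbounded unless the velocity does.
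\end{abstract}

\section{Introduction}

{\bf Blow-up in Keller-Segel-fluid systems.}\quad
Cells that secrete their own attractant in a liquid are carried by the flow, and their weight sets the liquid in motion. In a bounded domain $\Omega\subset\R^3$, a standard model for this is
\begin{equation}\label{0}
\left\{\begin{array}{ll}
n_t+u\cdot\nabla n=\Delta n-\chi\nabla\cdot\big(n(1+n)^{-\alpha}\nabla c\big),&x\in\Omega,\ t>0,\\[1mm]
\eps c_t+u\cdot\nabla c=\Delta c-c+n,&x\in\Omega,\ t>0,\\[1mm]
u_t+\kappa(u\cdot\nabla)u=\Delta u+\nabla P+ng,\quad\nabla\cdot u=0,\quad&x\in\Omega,\ t>0,\\[1mm]
\partial_\nu n=\partial_\nu c=0,\quad u=0,&x\in\pO,\ t>0,\\[1mm]
(n,c,u)(\cdot,0)=(n_0,c_0,u_0),&x\in\Omega.
\end{array}\right.
\end{equation}
Here $\chi>0$, $\eps>0$ and $\kappa\in\R$, the constant vector $g\in\R^3$ represents gravity, and $\alpha\ge0$ measures saturation of the chemotactic response.

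Without fluid, all solutions are bounded if $\alpha>\frac13$, while for $\alpha<\frac13$ some are not (\cite{HW}, \cite{CS}). For $\kappa=0$ and $\eps=1$, boundedness in (\ref{0}) was proved for $\alpha>\frac12$ in \cite{WX}, and then for all $\alpha>\frac13$ by Winkler \cite{W18}, who left the case of equality open. Wang, Winkler and Xiang \cite{WWX} justified the limit $\eps\searrow0$ on every time interval on which $\nabla c$ and $u$ satisfy suitable $\eps$-independent bounds; see also \cite{Mi} and \cite{RTY} for fluid-free systems. These results concern regimes in which no singularity forms.

The closest blow-up result is due to Li and Zhou \cite{LZ}. They treat $\alpha=0$ in $\R^3$, with the second equation replaced by $-\Delta c=n$. For their solutions $\|u(\cdot,t)\|_{L^\infty}$ grows like $|\ln(T-t)|$. As they point out, $u$ then still belongs to the regularity class $L^2((0,T);L^\infty)$, and their proof rests on the fluid being subcritical with respect to the scaling of the collapse.

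\medskip\noindent
{\bf Problem setting and main objectives.}\quad
We ask whether chemotaxis can drive the fluid out of the classical regularity classes, and whether the parabolic-elliptic simplification then describes the singularity correctly.

Scaling shows where to look. Up to lower order terms, the first two equations in (\ref{0}) are invariant under parabolic dilations by a factor $\lambda$ if $u$ is multiplied by $\lambda$, $n$ by $\lambda^{2/(1-\alpha)}$, and $c$ by $\lambda^{2\alpha/(1-\alpha)}$. The fluid equation requires the force to be multiplied by $\lambda^3$. The two conditions agree exactly when
\begin{equation}\label{al}
\alpha=\tfrac13,
\end{equation}
which we assume from now on. In this case mass is scale invariant, and the fluid does not become negligible as the collapse proceeds.

Let $Q$ be the Lane-Emden profile. That is, $Q=0$ outside the unit ball $B_1$, and $Q^{1/3}$ is the positive radial solution of $-3\Delta Q^{1/3}=Q$ in $B_1$ which vanishes on $\partial B_1$. We write
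\[
m_*:=\int_{\R^3}Q,\qquad Q_{\lambda,\xi}(x):=\lambda^{-3}Q\Big(\frac{x-\xi}\lambda\Big).
\]
Montaru \cite{Mo} identified $m_*$ as the critical mass for radial solutions of the fluid-free parabolic-elliptic problem $n_t=\Delta n-\nabla\cdot(n^{2/3}\nabla c)$, $-\Delta c=n$. He also found self-similar blow-up solutions with slightly larger mass. His arguments use a reduction to a scalar equation in one space variable, which is not available for (\ref{0}).

Our initial data always satisfy
\begin{equation}\label{init}
\begin{array}{l}
0\le n_0\in W^{1,\infty}(\Omega),\quad n_0\not\equiv0,\quad 0\le c_0\in W^{1,\infty}(\Omega),\\[1mm]
u_0\in W^{2,\infty}(\Omega;\R^3),\quad\nabla\cdot u_0=0,\quad u_0|_{\pO}=0.
\end{array}
\end{equation}

\medskip\noindent
{\bf Main results I. Stable collapse with a singular velocity.}\quad
For $R>0$, let $X_R$ be the set of triples $(n_\star,c_\star,u_0)$ such that $n_\star\ge0$, $c_\star\ge0$, $\partial_\nu c_\star|_{\pO}=0$, $\nabla\cdot u_0=0$, $u_0|_{\pO}=0$ and
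\[
\|n_\star\|_{C^1(\bom)}+\|c_\star\|_{C^3(\bom)}+\|u_0\|_{C^2(\bom)}\le R.
\]
To such a background we add a small droplet of slightly supercritical mass:
\begin{equation}\label{data}
\chi^{\frac32}n_0=(1+b)Q_{\lambda_0,x_0}+n_\star,\qquad
\chi^{\frac32}c_0=(1+b)(1-\Delta)^{-1}Q_{\lambda_0,x_0}+c_\star .
\end{equation}
Here and below, $1-\Delta$ is understood with Neumann boundary conditions.

\begin{theo}\label{t1}
Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary, and let $\alpha=\frac13$, $\kappa\in\R$, $\eps_1\ge1$ and $R>0$. Then there is $b_0>0$ such that to each $b\in(0,b_0)$ there correspond $g_0>0$ and $L>1$ with the following property.

Whenever $\chi>0$, $x_0\in\Omega$ and $0<|g|\le g_0\chi^{3/2}$, there is $\lambda_*>0$ such that for all $\lambda_0\in(0,\lambda_*)$, $\eps\in(0,\eps_1]$ and $(n_\star,c_\star,u_0)\in X_R$, the classical solution of (\ref{0}), (\ref{data}) blows up at a time $T\in[\lambda_0^2,L\lambda_0^2]$. There is a point $x_T\in B_{L\lambda_0}(x_0)$ such that for all $t\in((1-\frac1L)T,T)$,
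\begin{gather}
\|n(\cdot,t)\|_{L^\infty(\Omega)}\asymp(T-t)^{-\frac32},\qquad
\int_{B_{L\sqrt{T-t}}(x_T)}n(\cdot,t)\ge m_*\chi^{-\frac32},\label{1n}\\
\|u(\cdot,t)\|_{L^p(\Omega)}\asymp(T-t)^{-\frac12+\frac3{2p}}\qquad\mbox{for each }p\in(3,\infty],\label{1p}\\
\|u(\cdot,t)\|_{L^3(\Omega)}^3\asymp|\ln(T-t)|.\label{13}
\end{gather}
The positive constants implicit in $\asymp$ do not depend on $t$, $\eps$ or $(n_\star,c_\star,u_0)$. Moreover, $u\in L^\infty((0,T);L^2(\Omega))\cap L^2((0,T);W^{1,2}(\Omega))$.
\end{theo}

By (\ref{1p}) and (\ref{13}), $u$ belongs to none of the spaces $L^s((0,T);L^p(\Omega))$ with $\frac2s+\frac3p=1$ and $3\le p\le\infty$. This includes the endpoint space of \cite{ESS}. The rates in (\ref{1p}) are those of Leray's backward self-similar ansatz \cite{Le}, which for the unforced equations is ruled out by \cite{NRS} and \cite{Ts}.

Since the background is arbitrary, the blow-up is stable under nonradial perturbations of all three components, and $u_0=0$ is allowed. Every total mass above $m_*\chi^{-3/2}$ occurs for suitable $R$ and $b$. Any given gravity is admissible if $\chi$ is large. The choice $\kappa=0$ shows that the condition $\alpha>\frac13$ in \cite{W18} cannot be relaxed to $\alpha\ge\frac13$.

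We do not treat strong gravity at fixed $\chi$, and we do not prove convergence to an exactly self-similar profile. The inertial term is a small perturbation in our solutions. The mechanism is therefore different from that of the recent Navier-Stokes singularities with smooth forcing (see \cite{LR}), and from that of the unforced singularities announced in \cite{AB}.

\medskip\noindent
{\bf Main results II. The fast signal diffusion limit up to the singularity.}\quad
The uniformity in $\eps$ provides the bounds assumed in \cite{WWX} on the whole life span of these solutions.

\begin{theo}\label{t2}
In the situation of Theorem \ref{t1} let $\Omega$ be convex, and fix the initial data. Denote the solutions by $(n_\eps,c_\eps,u_\eps)$ and their blow-up times by $T_\eps$. Then $T_\eps$ converges to some $T_0\in(0,\infty)$ as $\eps\searrow0$. For each $T'<T_0$ we have $(n_\eps,u_\eps)\to(n,u)$ uniformly in $\bom\times[0,T']$, where $(n,c,u)$ is a classical solution in $\Omega\times(0,T_0)$ of the problem obtained from (\ref{0}) by setting $\eps=0$ and dropping the initial condition for $c$. This solution satisfies (\ref{1n})--(\ref{13}) with $T=T_0$.
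\end{theo}

\noindent
{\bf Main results III. No blow-up without a singular velocity.}\quad
The singularity of $u$ is not peculiar to our construction. The next statement involves no smallness condition.

\begin{theo}\label{t3}
Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary, and let $\alpha=\frac13$, $\chi>0$, $\eps>0$, $\kappa\in\R$ and $g\neq0$. For all data satisfying (\ref{init}) there is $C>0$ such that throughout the maximal existence interval,
\begin{equation}\label{slave}
\|n(\cdot,t)\|_{L^\infty(\Omega)}\le C\Big(1+\sup_{0<s<t}\|u(\cdot,s)\|_{L^\infty(\Omega)}\Big)^3 .
\end{equation}
\end{theo}
By Theorem \ref{t1}, the exponent $3$ is optimal.

\medskip\noindent
{\bf Key steps in our analysis.}\quad
We follow the droplet through infinitely many time steps whose length is the square of its current radius $\lambda$. Negative energy and nearly critical mass keep its shape close to $Q$, by the variational characterization in \cite{BCL}. This use of a slightly supercritical mass is modelled on the theory of the mass-critical Schr\"odinger equation (\cite{MR}). Since there is no steady state with the mass of the droplet, each step lowers the energy by a fixed multiple of $\frac1\lambda$. This forces $\lambda$ to decay geometrically.

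Three difficulties have to be overcome.
\begin{itemize}
\item The flow destroys the gradient structure, and the usual energy produces an error of order $\frac1\eps$. In Section \ref{s4} we modify the energy so that the error is independent of $\eps$.
\item Any fixed loss of mass per step, however small, would eventually make the droplet subcritical. The drift is sublinear in $n$ and hence very strong at low densities. In Section \ref{s5} we use this to build a compactly supported barrier which reduces the loss per step to the summable amount $\lambda$.
\item The Stokes kernel changes sign, so that lower bounds for $u$ are not immediate. In Section \ref{s7} we obtain them from a solenoidal caloric test field whose component along $g$ is positive.
\end{itemize}
Sections \ref{s2} and \ref{s3} provide the linear and regularity theory and the proof of Theorem \ref{t3}. The induction is carried out in Section \ref{s6}.

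\section{Preliminaries}\label{s2}

We abbreviate $\|\cdot\|_p:=\|\cdot\|_{L^p}$, write $[\,\cdot\,]$ for the spatial H\"older seminorm of order $\frac12$, and let $\Gamma(x):=\frac1{4\pi|x|}$.

Replacing $(n,c,g)$ by $(\chi^{3/2}n,\chi^{3/2}c,\chi^{-3/2}g)$ turns the first equation in (\ref{0}) into
\[
n_t+u\cdot\nabla n=\Delta n-\nabla\cdot(f(n)\nabla c),\qquad f(n):=n(a+n)^{-\frac13},\quad a:=\chi^{\frac32},
\]
and leaves the other equations unchanged. We use this normalization throughout. It removes $\chi$ from (\ref{data}) and from the condition on $g$.

The rescaled functions
\begin{equation}\label{resc}
(v,w,U)(y,s):=(\lambda^3n,\lambda c,\lambda u)(\xi+\lambda y,\bar t+\lambda^2s)
\end{equation}
satisfy the same fluid equation, and
\begin{equation}\label{veq}
v_s+U\cdot\nabla v=\Delta v-\nabla\cdot(f_\lambda(v)\nabla w),\qquad f_\lambda(v):=v(a\lambda^3+v)^{-\frac13}\le v^{\frac23}.
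\end{equation}

By standard local theory (\cite{W12}, \cite[Lemma 2.1]{W18}), data as in (\ref{init}) generate a unique classical solution on a maximal interval $(0,\tm)$. It conserves $\io n$, and $n>0$ for $t>0$. Moreover,
\begin{equation}\label{ext}
\tm<\infty\quad\mbox{implies}\quad\limsup_{t\nearrow\tm}\big(\|n\|_\infty+\|c\|_{W^{1,\infty}}+\|u\|_\infty\big)=\infty .
\end{equation}
The criterion is usually stated with a fractional Stokes norm of $u$. That norm stays bounded as long as $n$ and $u$ do.

\subsection{Linear estimates}

The Gaussian bounds for the Neumann heat kernel and its derivatives (\cite[Chapter IV]{LSU}) give
\begin{equation}\label{heat}
\|\nabla^ke^{\sigma(\Delta-1)}\varphi\|_p\le C\sigma^{-\frac k2-\frac32(\frac1q-\frac1p)}\|\varphi\|_q
\qquad(\sigma>0,\ 0\le k\le2,\ 1\le q\le p\le\infty).
\end{equation}
For $\sigma\le1$ and $\Phi\cdot\nu|_{\pO}=0$ they also give
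\begin{equation}\label{heat2}
\|\Delta e^{\sigma\Delta}\varphi\|_\infty\le C\sigma^{-\frac34}[\varphi],\qquad
[e^{\sigma\Delta}\varphi]\le C[\varphi],\qquad
[e^{\sigma\Delta}\nabla\cdot\Phi]\le C\sigma^{-\frac34}\|\Phi\|_\infty .
\end{equation}
Other H\"older bounds will be obtained from $[\varphi]^2\le C\|\varphi\|_\infty\|\nabla\varphi\|_\infty$.

For $k=0$, the bound (\ref{heat}) remains true for the evolution operator of $z_\sigma+V\cdot\nabla z=\Delta z-z$, with a constant independent of $V$, if $V$ is solenoidal and vanishes on $\pO$. This is Nash's argument \cite{Na}: the drift drops out of the $L^1$ and $L^2$ estimates for the equation and its adjoint.

Let $A$ be the Stokes operator and $\mathcal P$ the Helmholtz projection. For $\tau>0$, $k,l\in\{0,1\}$ and $1<q\le p\le\infty$ with $q<\infty$, we have (\cite{Gi})
\begin{equation}\label{stokes}
\|\nabla^ke^{-\tau A}\mathcal P(\nabla\cdot)^l\varphi\|_p\le C\tau^{-\frac{k+l}2-\frac32(\frac1q-\frac1p)}\|\varphi\|_q .
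\end{equation}
Also, $\|e^{-\tau A}u_0\|_{C^1}\le CR$ for $u_0$ as in the definition of $X_R$.

Finally, (\ref{heat}) implies
\begin{equation}\label{pot}
\|(1-\Delta)^{-1}\varphi\|_\infty\le C\|\varphi\|_1^{\frac23}\|\varphi\|_\infty^{\frac13},\qquad
\|\nabla(1-\Delta)^{-1}\varphi\|_\infty\le C\|\varphi\|_1^{\frac13}\|\varphi\|_\infty^{\frac23}.
\end{equation}
The Green function of $1-\Delta$ differs from $\Gamma(x-y)$ by a function which is bounded, together with its gradient in $x$, as long as $y$ stays in a compact subset of $\Omega$.

\subsection{The Lane-Emden profile}

For nonnegative $v\in L^1(\R^3)\cap L^\infty(\R^3)$ let
\[
F(v):=\frac94\int v^{\frac43}-\frac12\int v\,\Gamma*v .
\]
After a change of normalization, the results of \cite[Section 3]{BCL} state that
\begin{equation}\label{hls}
F(v)\ge\frac94\Big(1-\Big(\frac{\|v\|_1}{m_*}\Big)^{\frac23}\Big)\int v^{\frac43},
\end{equation}
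and that the functions of mass $m_*$ with $F(v)=0$ are exactly the $Q_{\lambda,\xi}$.

We also use \cite[Theorem 2.2]{CHVY}. It implies that a nonnegative $v\in L^1\cap L^\infty$ with $v^{4/3}\in W^{1,2}_{loc}$ and $\nabla v^{4/3}=\frac43v\nabla\Gamma*v$ is radially nonincreasing about some point.

Given $K>0$, let $\K_b$ be the set of nonnegative $v\in C^0(\R^3)$ which vanish outside $B_5$ and satisfy $\|v\|_\infty+[v]\le K$ and $\int v=(1+b)m_*$. This set is compact under uniform convergence.

\begin{lem}\label{static}
Let $K>0$ and $b\in(0,1)$.

(i) We have $F\ge-C(K)\,b$ on $\K_b$.

(ii) Let $\gamma>0$. If $b$ is small in terms of $\gamma$ and $K$, then each $v\in\K_b$ with $F(v)\le0$ satisfies $\|v-Q_{\lambda,\xi}\|_\infty\le\gamma$ for some $\lambda>0$ and $\xi\in\R^3$.

(iii) There is $\delta_1=\delta_1(b,K)\in(0,1]$ such that $\|\nabla v-v^{2/3}\nabla\Gamma*v\|_{L^2(B_6)}\ge\delta_1$ for all $v\in\K_b\cap W^{1,2}(B_6)$.
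\end{lem}
\proof
Part (i) follows from (\ref{hls}). If (ii) failed along a sequence $b\to0$, a uniform limit would have mass $m_*$ and satisfy $F\le0$. It would then be some $Q_{\lambda,\xi}$, a contradiction.

If (iii) failed, compactness would provide $v\in\K_b$ with $\nabla v=v^{2/3}\nabla\Gamma*v$ in $\R^3$. Then $v\in C^1$, and by the symmetry result above, $v$ is radial and $\{v>0\}$ is a ball. In this ball $3v^{1/3}-\Gamma*v$ is constant, so that $-3\Delta v^{1/3}=v$. Scaling and uniqueness for the radial initial value problem give $v=Q_{\lambda,\xi}$. This contradicts $\int v>m_*$.
\qed

\section{Estimates at a slowly varying scale. Proof of Theorem \ref{t3}}\label{s3}

Suppose that $c_0\in C^2(\bom)$ with $\partial_\nu c_0|_{\pO}=0$. For $t<0$ we put $c:=c_0$, $u:=0$ and $N:=(1-\Delta)c_0$, and for $t\ge0$ we put $N:=n$. With $H:=N-u\cdot\nabla c$, the equation $\eps c_t=\Delta c-c+H$ then holds also for negative times. Hence
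\begin{equation}\label{duh}
c(t)=e^{\sigma(\Delta-1)}c(t-\eps\sigma)+\int_0^\sigma e^{\varsigma(\Delta-1)}H(t-\eps\varsigma)\,d\varsigma
\qquad(\sigma>0,\ t<\tm).
\end{equation}
This representation leads to bounds which do not degenerate as $\eps\searrow0$.

\begin{lem}\label{reg}
For $K>0$ and $\eps_1\ge1$ there is $C=C(K,\eps_1,\Omega)$ with the following property. Let $\eps\le\eps_1$ and $T'\in(0,\tm)$. Let $\Lambda:(-\infty,T']\to(0,1]$ take finitely many values and satisfy
\begin{equation}\label{slow}
\tfrac12\Lambda(t)\le\Lambda(t')\le2\Lambda(t)\qquad\mbox{whenever }0\le t-t'\le\Lambda(t)^2.
\end{equation}
Assume that $[n_0]\le K\Lambda(0)^{-7/2}$, and that for $t\le T'$,
\[
\|N\|_1\le K,\qquad\|N\|_\infty\le K\Lambda^{-3},\qquad\|u\|_\infty\le\Lambda^{-1}.
\]
Then for $p\in\{4,\infty\}$,
\begin{equation}\label{reg1}
\|c\|_p\le C\Lambda^{\frac3p-1},\quad\|\nabla c\|_p\le C\Lambda^{\frac3p-2}\quad(t\le T'),\qquad
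[n]\le C\Lambda^{-\frac72}\quad(0\le t\le T').
\end{equation}
If moreover $[N]\le K\Lambda^{-7/2}$ for $t<0$ and $[u]\le\Lambda^{-3/2}$ for $t\le T'$, then $\|\Delta c\|_\infty\le C\Lambda^{-3}$ for $t\le T'$.
\end{lem}
\proof
Fix $t$, and let $\ell:=\Lambda(t)$ and $\sigma_0:=\ell^2/\eps_1$. By (\ref{slow}), $\Lambda(t-\eps\sigma)$ is comparable to $\ell$ for $\sigma\le\sigma_0$. We represent $c$ by means of the evolution operator which includes the drift. The flow-independent version of (\ref{heat}) gives
\[
\|c(t)\|_p\le C\int_0^{\sigma_0}\|N(t-\eps\sigma)\|_p\,d\sigma+CK\int_{\sigma_0}^\infty\sigma^{-\frac32(1-\frac1p)}d\sigma\le C\ell^{\frac3p-1},
\]
because $p>3$.

The number $Y:=\sup_{t\le T'}\Lambda^{2-3/p}\|\nabla c\|_p$ is finite. Using (\ref{duh}) with $\sigma=\vartheta\sigma_0$, $\vartheta\in(0,1)$, we obtain
\[
Y\le C\vartheta^{-\frac12}+C\vartheta^{\frac12}(1+Y).
\]
A small $\vartheta$ yields $Y\le C$. Thus $\|H\|_\infty\le C\Lambda^{-3}$, and (\ref{duh}) with $\sigma=\sigma_0$ gives $[\nabla c(t)]\le C\ell^{-5/2}$.

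Next, $\|f(n)\nabla c+nu\|_\infty\le C\Lambda^{-4}$. Duhamel's formula for $n$ on the interval from $\max\{0,t-\ell^2\}$ to $t$, with (\ref{heat}) and (\ref{heat2}), shows that $[n(t)]\le C\ell^{-7/2}$.

Under the additional assumptions we now have $[H]\le C\Lambda^{-7/2}$. Then (\ref{duh}) and (\ref{heat2}) give $\|\Delta c(t)\|_\infty\le C\sigma_0^{-1}\ell^{-1}+C\sigma_0^{1/4}\ell^{-7/2}\le C\ell^{-3}$.
\qed

This already suffices for our result on general solutions.

\medskip
\proofof{t3}
After moving the initial time forward slightly, we may assume that $c_0\in C^2(\bom)$ with $\partial_\nu c_0=0$. If (\ref{slave}) fails, there are times $t_j$ and points $x_j\in\bom$ such that
\[
\lambda_j^{-3}:=n(x_j,t_j)=\sup_{t\le t_j}\|n(\cdot,t)\|_\infty\to\infty,\qquad
\lambda_j\sup_{t\le t_j}\|u(\cdot,t)\|_\infty\to0 .
\]
For large $j$, Lemma \ref{reg} applies with $\Lambda\equiv\lambda_j$. Rescale by (\ref{resc}) around $(x_j,t_j)$ and consider $s\in[-1,0]$. Then $v_j$, $[v_j]$ and $\nabla w_j$ are bounded, $v_j(0,0)=1$, and $U_j\to0$ uniformly.

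By (\ref{veq}), the $v_j$ are also locally equicontinuous in time. Along a subsequence, the rescaled domains converge to a set $\Omega_\infty$ which is $\R^3$ or a half-space, and $v_j\to v$ locally uniformly in $\Omega_\infty\times[-1,0]$. The H\"older bound shows that $v\not\equiv0$, and $v(\cdot,s)$ is integrable for each $s$.

Passing to the limit in the weak form of the fluid equation gives $\iint v\,g\cdot\psi=0$ for all solenoidal $\psi\in C_0^\infty(\Omega_\infty\times(-1,0))$. Hence $\nabla v\times g=0$. So $v(\cdot,s)$ is constant on each nonempty section of $\Omega_\infty$ by a plane orthogonal to $g$. These sections are planes or half-planes, so integrability forces $v\equiv0$, a contradiction.
\qed

For the construction we also need the converse kind of estimate, in which the density controls the velocity.

\begin{lem}\label{fluid}
Let $\|u_0\|_{C^2}\le R$ and $\io n_0\le M$. There is $C=C(\Omega,\kappa,R,M)$ with the following property. Suppose that $T'<\tm$, $T'<T_*\le1$ and $L\ge1$, that
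\[
\|n(\cdot,t)\|_3\le\frac L{T_*-t}\quad\mbox{on }[0,T'],\qquad\mbox{and that}\qquad T_*^{\frac18}\le L|g|\le\frac1C .
\]
Then on $[0,T']$, with $d:=T_*-t$,
\begin{equation}\label{fl}
d^{\frac18}\|u\|_4+d^{\frac12}\|u\|_\infty+d^{\frac34}[u]\le CL|g|,\qquad\|u\|_{L^{3,\infty}(\Omega)}\le C.
\end{equation}
\end{lem}
\proof
Let $X(t)$ be the supremum of $d^{1/8}\|u\|_4+d^{1/2}\|u\|_\infty$ over $[0,t]$. At the time $t-\tau$ we have $\|u\otimes u\|_4\le X^2(d+\tau)^{-5/8}$ and $\|u\otimes u\|_{12}\le X^2(d+\tau)^{-7/8}$. Duhamel's formula and (\ref{stokes}) therefore give
\begin{align*}
\|u(t)\|_4&\le C+C\int_0^t\Big(L|g|\,\tau^{-\frac18}(d+\tau)^{-1}+X^2\tau^{-\frac12}(d+\tau)^{-\frac58}\Big)d\tau,\\
\|u(t)\|_\infty&\le C+C\int_0^t\Big(L|g|\,\tau^{-\frac12}(d+\tau)^{-1}+X^2\tau^{-\frac58}(d+\tau)^{-\frac78}\Big)d\tau,\\
[u(t)]&\le C+C\int_0^t\Big(L|g|\,\tau^{-\frac34}(d+\tau)^{-1}+X^2\tau^{-\frac78}(d+\tau)^{-\frac78}\Big)d\tau .
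\end{align*}
Hence the first expression in (\ref{fl}) is at most $C(T_*^{1/8}+L|g|+X^2)$. Since $X$ is continuous and $X(0)\le CT_*^{1/8}$, the first claim follows.

For the second claim, split Duhamel's integral at $\tau=\tau_0\in(0,1]$. By the second line above, the initial term and the part with $\tau>\tau_0$ are bounded by $C\tau_0^{-1/2}$ in $L^\infty$. At the time $t-\tau$ we also have $|g|\,\|n\|_2\le C\tau^{-3/4}$ and $\|u\otimes u\|_2\le C\tau^{-1/4}$. So the remaining part is bounded by $C\tau_0^{1/4}$ in $L^2$. By Chebyshev's inequality, the set $\{|u|>2C\tau_0^{-1/2}\}$ has measure at most $\tau_0^{3/2}$.
\qed

\section{An energy inequality uniform in $\eps$}\label{s4}

Define $G$ by $G''=1/f$, $G(0)=0$ and $G'(s)-3s^{1/3}\to0$ as $s\to\infty$. Since
\[
0\le\frac1{f(s)}-s^{-\frac23}\le\min\big\{a^{\frac13}s^{-1},\,as^{-\frac53}\big\},
\]
we have
\begin{equation}\label{G}
\big|G(s)-\tfrac94s^{\frac43}\big|\le C(a)(1+s)\qquad\mbox{for }s\ge0 .
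\end{equation}
Let
\[
\bar c:=(1-\Delta)^{-1}n,\qquad h:=c-\bar c,\qquad z:=(1-\Delta)h,\qquad\mu:=G'(n)-c .
\]
For $\theta\in(0,1]$ we consider
\[
E:=\io G(n)-\frac12\io n\bar c+\frac\theta2\|h\|_{W^{1,2}}^2,\qquad
\D:=\io f(n)|\nabla\mu|^2+\io z^2 .
\]
The choice $\theta=1$ gives the usual free energy. For small $\eps$ we take $\theta$ proportional to $\eps$ instead.

\begin{lem}\label{energy}
Let $M>0$ and $\eps_1\ge1$. There are $K_1\ge1$ and $C>0$, depending only on $\Omega$, $M$ and $\eps_1$, such that if $\io n_0\le M$, $\eps\le\eps_1$ and $\theta=\min\{1,K_1\eps\}$, then
\[
E'+\frac1C\D\le C\Big(\io n(a+n)^{\frac13}|u|^2+\|nu\|_{6/5}^2+\|u\cdot\nabla c\|_2^2\Big)\qquad\mbox{on }(0,\tm).
\]
\end{lem}
\proof
We have $n_t=\nabla\cdot(f(n)\nabla\mu-nu)$ and $\eps c_t=-z-u\cdot\nabla c$. Moreover,
\[
\frac d{dt}\Big(\io G(n)-\frac12\io n\bar c\Big)=\io(\mu+h)n_t,\qquad
\frac12\frac d{dt}\|h\|^2_{W^{1,2}}=\io zc_t-\io hn_t .
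\]
Writing $D:=\io f(n)|\nabla\mu|^2$, we obtain
\begin{align*}
E'={}&-D-\frac\theta\eps\|z\|_2^2-(1-\theta)\io f(n)\nabla\mu\cdot\nabla h\\
&+\io nu\cdot\nabla\mu+(1-\theta)\io nu\cdot\nabla h-\frac\theta\eps\io z\,u\cdot\nabla c .
\end{align*}
Elliptic regularity gives $\|\nabla h\|_6\le C\|z\|_2$. Since $f(n)\le n^{2/3}$, it follows that
\[
\io f(n)|\nabla h|^2\le M^{\frac23}\|\nabla h\|_6^2\le C_1\|z\|_2^2 .
\]
Let $K_1:=4C_1+1$. Then either $\theta=1$ or $\frac\theta\eps=K_1$. In both cases the third term in $E'$ is at most $\frac14D+\frac\theta{4\eps}\|z\|_2^2$. The last three terms are handled by Young's inequality, using $n^2/f(n)=n(a+n)^{1/3}$ and $\frac1{\eps_1}\le\frac\theta\eps\le K_1$.
\qed

\section{A barrier against the loss of mass}\label{s5}

Let $\alpha_0:=\frac{m_*}{200\pi}$. Then $-\frac y{|y|}\cdot\nabla\Gamma*Q\ge2\alpha_0$ for $2\le|y|\le5$. The next lemma says that almost no mass escapes through a thinly populated annulus in which the signal gradient points inward. It requires no information on the solution outside this annulus.

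\begin{lem}\label{moat}
For each $K>0$ there is $\eta_1>0$ such that the following holds whenever $\lambda$ is small in terms of $K$ and $a$. Let $(v,w,U)$ be given by (\ref{resc}) on a rescaled domain $\Omega'\supset\overline B_6$, for $0\le s\le s_*\le1$. Suppose that for these $s$ and for $2\le|y|\le5$,
\[
v\le\eta_1,\qquad|U|\le1,\qquad\Delta w\ge-K,\qquad-\frac y{|y|}\cdot\nabla w\ge\alpha_0 .
\]
Then
\[
\int_{B_{5-2s}}v(\cdot,s)\ge\int_{B_4}v(\cdot,0)-\lambda\qquad\mbox{for all }s\in[0,s_*].
\]
\end{lem}
\proof
Fix an integer $k\ge\max\{3,9K/\alpha_0\}$. Let $c_1:=\frac{\alpha_0}{3(k+9)}$, $\vartheta:=3^{-k}(c_1/2)^3$ and $\eta_1:=\vartheta/2$. For $|y|\ge2$ put
\[
V:=\vartheta d^k,\qquad d:=(5-2s-|y|)_+\in[0,3],
\]
and let
\[
\mathcal R:=V_s+U\cdot\nabla V-\Delta V+\nabla\cdot(f_\lambda(V)\nabla w).
\]
Where $d>0$, we have $V_s+U\cdot\nabla V-\Delta V\ge-k(k+9)V/d^2$. Since $Vf_\lambda'(V)\ge\frac23f_\lambda(V)$, we also have
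\[
\nabla\cdot(f_\lambda(V)\nabla w)\ge f_\lambda(V)\Big(\frac{2k\alpha_0}{3d}-K\Big)\ge\frac{k\alpha_0}{3d}f_\lambda(V).
\]
Therefore
\[
\mathcal R\ge k(k+9)\frac V{d^2}\Big(\frac{c_1d}{(a\lambda^3+V)^{1/3}}-1\Big).
\]
By the choice of $\vartheta$, $(a\lambda^3+V)^{1/3}\le a^{1/3}\lambda+\frac{c_1}2d$. So $\mathcal R\ge0$ outside the layer $0<d<2a^{1/3}\lambda/c_1$, and in this layer $\mathcal R\ge-Cd$. Consequently $\int\mathcal R_-\le Ca^{2/3}\lambda^2\le\lambda$ for small $\lambda$.

In $\Omega'\setminus\overline B_2$, the difference $Z:=v-V$ satisfies
\[
Z_s=\Delta Z-\nabla\cdot\big((f_\lambda(v)-f_\lambda(V))\nabla w+ZU\big)-\mathcal R .
\]
Its flux through $\partial\Omega'$ vanishes. On $\partial B_2$ we have $d\ge1$ and hence $Z<0$. We test with smooth approximations of the indicator function of $\{Z>0\}$. Since $f_\lambda$ is Lipschitz, this yields
\[
\int Z_+(\cdot,s)\le\int Z_+(\cdot,0)+\lambda .
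\]
At $s=0$ we have $Z<0$ for $2\le|y|\le4$, and at time $s$ we have $V=0$ for $|y|\ge5-2s$. Thus
\[
\int_{\Omega'\setminus B_{5-2s}}v(\cdot,s)\le\int_{\Omega'\setminus B_4}v(\cdot,0)+\lambda ,
\]
and conservation of mass completes the proof.
\qed

\section{The collapse}\label{s6}

From now on the data are given by (\ref{data}), and $\theta$ is as in Lemma \ref{energy}. We use the following conventions.
\begin{itemize}
\item Constants $C$ depend only on $\Omega$, $\kappa$, $\eps_1$ and $R$.
\item Constants $L$ may in addition depend on $b$, but not on $g$, $a$, $x_0$ or $\lambda_0$.
\item The symbol $o(1)$ denotes quantities which tend to zero as $\lambda_0\to0$, uniformly with respect to $\eps$, the background, the time and the step index.
\end{itemize}
Small positive parameters are fixed in the order
\[
\eta,\quad\eta',\quad b,\quad\delta,\quad g_0,\quad\lambda_*,
\]
each one small in terms of its predecessors. Only $\lambda_*$ may depend on $a$, $x_0$ and $g$. We require $\eta\le\frac1{10}$ and $2\eta'<\eta$. We choose $\eta'$ so small that
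\begin{equation}\label{etap}
\|Q_{\lambda,\xi}-Q\|_\infty\le3\eta'\quad\mbox{implies}\quad|\lambda-1|+|\xi|\le\eta ,
\end{equation}
which is possible because $Q$ has a unique maximum point. The number $\delta$ is a small multiple of $\min\{b,\delta_1^2\}$. Here $\delta_1$ comes from Lemma \ref{static}, with $K$ the constant in (\ref{hoel}) below, which is of type $C$.

We construct radii $\lambda_i$ and centres $\xi_i$, starting from $\lambda_0$ and $\xi_0:=x_0$. We put $t_0:=0$ and $t_{i+1}:=t_i+\lambda_i^2$. Let $(v_i,w_i,U_i)$ be the rescaling (\ref{resc}) with the parameters $(\lambda_i,\xi_i,t_i)$, defined on $\Omega_i:=(\Omega-\xi_i)/\lambda_i$, and set
\[
E_i:=-E(t_i),\qquad m_i:=\int_{B_4}v_i(\cdot,0).
\]
We say that $(P_j)$ holds if the parameters are defined up to the index $j$, if $t_j<\tm$, and if
\begin{align}
&\|v_i(\cdot,s)-Q\|_\infty\le\eta\quad(i<j,\ 0\le s\le1),\qquad\|v_j(\cdot,0)-Q\|_\infty\le\eta',\label{Pa}\\
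&\Big|\frac{\lambda_{i+1}}{\lambda_i}-1\Big|+\frac{|\xi_{i+1}-\xi_i|}{\lambda_i}\le\eta\quad(i<j),\label{Pb}\\
&m_{i+1}\ge m_i-\lambda_i\quad(i<j),\label{Pc}\\
&\delta\le\lambda_iE_i\le1\quad(i\le j),\qquad E_{i+1}\ge(1+\delta)E_i\quad(i<j).\label{Pd}
\end{align}

Property $(P_0)$ holds. Indeed, $\|v_0(\cdot,0)-Q\|_\infty\le b\|Q\|_\infty+R\lambda_0^3$. Moreover, $h(\cdot,0)=c_\star-(1-\Delta)^{-1}n_\star$ is bounded in $W^{1,2}$, so that (\ref{G}) and $F(Q)=0$ give
\[
\lambda_0E_0=-F((1+b)Q)+o(1)=\frac94(1+b)^{\frac43}\big((1+b)^{\frac23}-1\big)\int Q^{\frac43}+o(1).
\]
We also note that $m_0\ge(1+b)m_*$.

\subsection{Estimates during one step}

In this subsection we assume $(P_j)$. We call $s_*\in(0,1]$ {\em admissible} if $T':=t_j+s_*\lambda_j^2<\tm$ and $\|v_j(\cdot,s)-Q\|_\infty\le\eta$ for all $s\le s_*$. We fix such an $s_*$. Let $\Lambda:=\lambda_0$ for $t<0$, $\Lambda:=\lambda_i$ on $[t_i,t_{i+1})$ for $i<j$, and $\Lambda:=\lambda_j$ on $[t_j,T']$.

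\begin{lem}\label{l61}
For $i\le j$ and $\gamma\in\{\frac12,1,2\}$,
\begin{equation}\label{geo}
\sum_{k=i}^j\lambda_k^\gamma\le L\lambda_i^\gamma .
\end{equation}
There is a constant $L$ such that with $\omega:=L|g|$ we have, on $[0,T']$,
\begin{equation}\label{uom}
\Lambda^{\frac14}\|u\|_4+\Lambda\|u\|_\infty+\Lambda^{\frac32}[u]\le\omega .
\end{equation}
All conclusions of Lemma \ref{reg} hold. In particular,
\begin{equation}\label{hoel}
\|v_j\|_\infty+[v_j]\le C\qquad\mbox{for }s\le s_* .
\end{equation}
Finally,
\begin{equation}\label{en}
E'+\frac1C\D\le C\omega^2\Lambda^{-3}\qquad\mbox{on }(0,T'].
\end{equation}
\end{lem}
\proof
By (\ref{Pd}), for $i\le k\le j$,
\[
\lambda_k\le\frac1{E_k}\le\frac{(1+\delta)^{i-k}}{E_i}\le\frac{(1+\delta)^{i-k}}\delta\,\lambda_i .
\]
This gives (\ref{geo}). In particular, $\Lambda\le L\lambda_0$ and $|\xi_j-x_0|\le L\lambda_0$.

With $T_*:=t_j+2\lambda_j^2$, it follows from (\ref{Pb}) and (\ref{geo}) that $\frac14\Lambda^2\le T_*-t\le L\Lambda^2$ on $[0,T']$. Hence $\|n\|_3\le C\Lambda^{-2}\le L/(T_*-t)$. Lemma \ref{fluid} applies once $g_0$ and then $\lambda_*$ are small, and it yields (\ref{uom}). We may assume that $\omega\le\eta$.

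By (\ref{Pb}), $\Lambda$ changes by at most a factor $2$ during five consecutive steps. A time interval $[t-\Lambda(t)^2,t]$ therefore reaches back at most five steps, and (\ref{slow}) holds. For $t<0$ we have $N=(1+b)Q_{\lambda_0,x_0}+(1-\Delta)c_\star$. Thus Lemma \ref{reg} applies with a constant $K$ of type $C$.

Inserting (\ref{uom}) and (\ref{reg1}) into Lemma \ref{energy} gives (\ref{en}). Here we use $a\le\Lambda^{-3}$, $\|n\|_{6/5}^2\le C\Lambda^{-1}$ and $\|u\cdot\nabla c\|_2\le\|u\|_4\|\nabla c\|_4\le C\omega\Lambda^{-3/2}$.
\qed

Since the droplet changes slowly, the signal is close to its equilibrium potential, and the barrier can be used.

\begin{lem}\label{l62}
For all $s\le s_*$ we have $\int_{B_{5-2s}}v_j(\cdot,s)\ge m_j-\lambda_j$.
\end{lem}
\proof
We verify the hypotheses of Lemma \ref{moat}. By Lemma \ref{l61}, $|\Delta w_j|\le C$ and $|U_j|\le1$. We require $\eta\le\eta_1$, so that $v_j\le\eta_1$ outside $B_1$. It remains to check the direction of $\nabla w_j$.

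Let $t\in[t_j,T']$ and $J\ge1$. If $\eta$ is small in terms of $J$, then by (\ref{Pb}) the interval $I:=[t-\eps_1J\lambda_j^2,t]$ reaches back at most $4\eps_1J+1$ steps, and $\frac12\lambda_j\le\Lambda\le2\lambda_j$ on $I$. Since $Q$ is Lipschitz with compact support, (\ref{Pa}), (\ref{Pb}), the form of $N$ for $t<0$, and $\omega\le\eta$ give
\[
\|H-Q_{\lambda_j,\xi_j}\|_\infty\le C(J)\,\eta\,\lambda_j^{-3}\qquad\mbox{on }I .
\]
The function $c_Q:=(1-\Delta)^{-1}Q_{\lambda_j,\xi_j}$ satisfies (\ref{duh}) with $H$ replaced by $Q_{\lambda_j,\xi_j}$. We subtract the two identities with $\sigma=J\lambda_j^2$, and use $\|c\|_\infty+\|c_Q\|_\infty\le C/\lambda_j$ on $I$. This yields
\[
\lambda_j^2\|\nabla c(t)-\nabla c_Q\|_\infty\le CJ^{-\frac12}+C(J)\,\eta .
\]
We choose first $J$ and then $\eta$ so that the right-hand side is at most $\alpha_0/2$.

By the properties of the Green function, $\lambda_j^2\nabla c_Q(\xi_j+\lambda_jy)=\nabla\Gamma*Q(y)+o(1)$ on $B_6$. Hence $-\frac y{|y|}\cdot\nabla w_j\ge\alpha_0$ for $2\le|y|\le5$.
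\qed

Conversely, the total duration of the process is too short for the background to feed the droplet or to concentrate elsewhere.

\begin{lem}\label{l63}
For all $s\le s_*$,
\[
\int_{B_5}v_j(\cdot,s)=(1+b)m_*+o(1),\qquad\|v_j(\cdot,s)\|_{L^\infty(\Omega_j\setminus B_5)}=o(1).
\]
\end{lem}
\proof
By Lemma \ref{l62}, (\ref{Pc}) and (\ref{geo}),
\begin{equation}\label{low}
\int_{B_5}v_j(\cdot,s)\ge(1+b)m_*-L\lambda_0 .
\end{equation}
From (\ref{G}) and (\ref{pot}) we have the rough bound $E\ge-C/\Lambda$. Since $E(t_i)<0$, (\ref{en}) shows that the integral of $\D$ over the $i$-th step is at most $C/\lambda_i$. For $i=j$ the step is taken up to $T'$.

Let $\rho:=\lambda_0^{1/4}$, and let $\zeta\in C^1(\bom)$ satisfy $|\nabla\zeta|\le C/\rho$. Since $\io f(n)\le C$,
\[
\Big|\frac d{dt}\io n\zeta\Big|=\Big|\io(f(n)\nabla\mu-nu)\cdot\nabla\zeta\Big|\le\frac C\rho\big(\D^{\frac12}+\Lambda^{-1}\big).
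\]
So $\io n\zeta$ varies on $[0,T']$ by at most $C\rho^{-1}\sum_i\lambda_i^{1/2}\le L\lambda_0^{1/4}$.

We apply this to cut-off functions. The mass in $B_{4\rho}(x_0)$ is at most $(1+b)m_*+o(1)$, and the mass in $B_\rho(x)$ is $o(1)$ whenever $|x-x_0|>3\rho$. Together with (\ref{low}), this proves the first claim. It also shows that the mass in $B_\rho(x)\setminus B_{5\lambda_j}(\xi_j)$ is $o(1)$, uniformly in $x$. As $\rho/\lambda_j\to\infty$, the second claim now follows from (\ref{hoel}).
\qed

The rescaled density is thus close to $\K_b$, and Lemma \ref{static} can be transferred to the solution.

\begin{lem}\label{l64}
Let $s\in(0,s_*]$ and $t=t_j+s\lambda_j^2$. Then
\begin{equation}\label{ED}
\lambda_jE(t)\ge-Cb,\qquad\lambda_j^3\D(t)\ge\frac{\delta_1^2}C .
\end{equation}
If moreover $E(t)\le0$ and $\|v_j(\cdot,s)-Q\|_\infty\le2\eta'$, then there are $\lambda'$ and $\xi'$ such that
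\begin{equation}\label{refit}
|\lambda'-1|+|\xi'|\le\eta,\qquad\|v_j(\cdot,s)-Q_{\lambda',\xi'}\|_\infty\le\frac{\eta'}2 .
\end{equation}
\end{lem}
\proof
It suffices to prove the claims along a subsequence of an arbitrary sequence of such situations in which $\lambda_0\to0$, with $b$, $g$, $a$ and $x_0$ fixed. Write $v:=v_j(\cdot,s)$ and $\lambda:=\lambda_j$. By (\ref{hoel}) and Lemma \ref{l63}, we may assume that $\|v-v_\infty\|_{L^\infty(\Omega_j)}\to0$ for some $v_\infty\in\K_b$.

Let $\bar w$ be the rescaling of $\bar c$ as in (\ref{resc}). The part of $v$ outside $B_5$ has bounded mass and tends to zero uniformly. By (\ref{pot}), its contributions to $\bar w$ and $\nabla\bar w$ also tend to zero uniformly. For the part inside $B_5$ we use the properties of the Green function. We obtain
\[
\lambda\io n\bar c\to\int v_\infty\,\Gamma*v_\infty,\qquad\nabla\bar w\to\nabla\Gamma*v_\infty\quad\mbox{uniformly in }B_6 .
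\]
With (\ref{G}) this gives $\liminf\lambda E(t)\ge F(v_\infty)$. Lemma \ref{static}(i) now yields the first inequality in (\ref{ED}).

Under the additional assumptions, $F(v_\infty)\le0$ and $\|v_\infty-Q\|_\infty\le2\eta'$. Lemma \ref{static}(ii) with $\gamma=\eta'/4$, combined with (\ref{etap}), then gives (\ref{refit}).

Finally, $f_\lambda(v)$ is bounded and $\|\nabla h\|_6\le C\|z\|_2$, so that rescaling gives
\begin{equation}\label{flux}
\|\nabla v-f_\lambda(v)\nabla w_j\|_2^2+\|\nabla w_j-\nabla\bar w\|_6^2\le C\lambda^3\D(t).
\end{equation}
Hence $\|\nabla v-f_\lambda(v)\nabla\bar w\|_{L^2(B_6)}^2\le C\lambda^3\D(t)$. Since $f_\lambda(v)\to v_\infty^{2/3}$ uniformly, weak lower semicontinuity and Lemma \ref{static}(iii) give $\delta_1^2\le C\liminf\lambda^3\D(t)$.
\qed

\subsection{Closing the induction}

\begin{lem}\label{l65}
Property $(P_j)$ implies that $s_*=1$ is admissible, and that $(P_{j+1})$ holds for a suitable choice of $\lambda_{j+1}$ and $\xi_{j+1}$.
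\end{lem}
\proof
Small $s_*$ are admissible because $\eta'<\eta$. By Lemma \ref{l61} and (\ref{ext}), the supremum of all admissible numbers is itself admissible. Call it $s_*$. From (\ref{en}), $E(t_j)<0$ and (\ref{ED}) we obtain
\[
\int_0^{s_*}\lambda_j^3\D(t_j+s\lambda_j^2)\,ds\le C(b+\omega^2).
\]
We test (\ref{veq}) with a nonnegative bump function of radius $r\in(0,1)$ and unit integral over $\Omega_j$, centred at an arbitrary point of $\Omega_j$. By (\ref{flux}), (\ref{uom}) and (\ref{hoel}),
\[
\|v_j(\cdot,s)-v_j(\cdot,0)\|_\infty\le Cr^{\frac12}+Cr^{-\frac52}(\sqrt b+\omega)\qquad\mbox{for }s\le s_* .
\]
For $r=(\sqrt b+\omega)^{1/3}$ the right-hand side is at most $C(\sqrt b+\omega)^{1/6}$. This is at most $\eta'$ when $b$ and $g_0$ are small. Hence $\|v_j(\cdot,s)-Q\|_\infty\le2\eta'<\eta$ for $s\le s_*$, and therefore $s_*=1$.

By (\ref{en}) and (\ref{ED}), and since $\delta$ and then $g_0$ are small,
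\begin{equation}\label{gain}
E_{j+1}\ge E_j+\frac1{\lambda_j}\Big(\frac{\delta_1^2}C-C\omega^2\Big)\ge E_j+\frac{2\delta}{\lambda_j}.
\end{equation}
In particular $E(t_{j+1})<0$, so Lemma \ref{l64} provides $(\lambda',\xi')$ at $s=1$. We put $\lambda_{j+1}:=\lambda'\lambda_j$ and $\xi_{j+1}:=\xi_j+\lambda_j\xi'$.

Then (\ref{Pb}) holds for $i=j$, and $\|v_{j+1}(\cdot,0)-Q\|_\infty\le(\lambda')^3\eta'/2\le\eta'$. Since $B_{3\lambda_j}(\xi_j)\subset B_{4\lambda_{j+1}}(\xi_{j+1})$, Lemma \ref{l62} gives $m_{j+1}\ge m_j-\lambda_j$.

It remains to check (\ref{Pd}). From (\ref{gain}) and $\lambda_jE_j\le1$ we get $E_{j+1}\ge(1+\delta)E_j$ and $\lambda_{j+1}E_{j+1}\ge2\lambda'\delta\ge\delta$. By (\ref{ED}), $\lambda_{j+1}E_{j+1}\le Cb\le1$.
\qed

Thus $(P_j)$ holds for all $j$. By (\ref{geo}) and (\ref{Pb}), the limits $T:=\lim t_j\in[\lambda_0^2,L\lambda_0^2]$ and $x_T:=\lim\xi_j$ exist. They satisfy $|\xi_j-x_T|\le L\lambda_j$, and
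\[
\tfrac14\Lambda(t)^2\le T-t\le L\Lambda(t)^2\qquad\mbox{on }[0,T).
\]
By (\ref{Pa}), $\|n\|_\infty\asymp\Lambda^{-3}$. Hence $T=\tm$. In view of (\ref{low}), (\ref{reg1}) and (\ref{uom}), we have for all $t\in[0,T)$
\begin{gather}
\|n\|_\infty\asymp(T-t)^{-\frac32},\qquad\int_{B_{L\sqrt{T-t}}(x_T)}n\ge m_*,\qquad\|\nabla c\|_\infty\le\frac L{T-t},\label{fin1}\\
(T-t)^{\frac18}\|u\|_4+(T-t)^{\frac12}\|u\|_\infty\le L|g| .\label{fin2}
\end{gather}
Lemma \ref{fluid} also gives $\|u\|_{L^{3,\infty}}\le C$ on $[0,T)$.

\section{The singularity of the velocity. Proof of Theorems \ref{t1} and \ref{t2}}\label{s7}

We translate so that $x_T=0$, and let $e:=g/|g|$. The vector field $W_0(x):=(e\times x)/|x|^2$ satisfies
\[
\curl W_0=\frac{2(e\cdot x)\,x}{|x|^4},\qquad\mbox{so that}\qquad e\cdot\curl W_0=\frac{2(e\cdot x)^2}{|x|^4}\ge0 .
\]
Let $W(\cdot,\tau)$ be the solution of the heat equation in $\R^3$ with initial value $W_0$. It is self-similar, and
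\begin{equation}\label{W}
|\nabla^kW(x,\tau)|\le C_k(|x|^2+\tau)^{-\frac{1+k}2},\qquad e\cdot\curl W>0 .
\end{equation}
Fix a smooth cut-off function $\zeta$ with $\zeta=1$ on $B_1$ and support in $B_2$. For $r\le\sqrt T$ and $s\in[T-r^2,T)$ define
\[
\Psi_r(x,s):=\curl\Big(\zeta\Big(\frac xr\Big)W(x,T-s)\Big).
\]
This field is solenoidal, and it has compact support in $\Omega$ because $T\le L\lambda_0^2$.

\begin{lem}\label{lower}
If $g_0$ is small, then there is $L$ such that whenever $0<T-t<r^2\le T$,
\[
\io u(\cdot,t)\cdot\Psi_r(\cdot,t)\ge\frac{|g|}L\ln\frac{r^2}{T-t}-L|g| .
\]
\end{lem}
\proof
Write $\Psi:=\Psi_r$ and $\tau:=T-s$. We integrate the identity
\[
\frac d{ds}\io u\cdot\Psi=\io n\,g\cdot\Psi+\io u\cdot(\Psi_s+\Delta\Psi)+\kappa\io(u\otimes u):\nabla\Psi
\]
over $s\in(T-r^2,t)$, and estimate the terms separately.

In $B_r$ we have $e\cdot\Psi=e\cdot\curl W>0$, and outside $B_r$ we have $|\Psi|\le Cr^{-2}$. By self-similarity, $\tau\,e\cdot\curl W$ has a positive lower bound, depending only on $L$, on the ball $B_{L\sqrt\tau}$ from (\ref{fin1}). Hence, with a larger constant $L_1$ of the same type,
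\[
\io n\,g\cdot\Psi\ge\frac{|g|}{L_1\tau}\,{\bf 1}_{\{\tau\le r^2/L_1\}}-\frac{C|g|}{r^2}.
\]
The time integral of this term is at least $\frac{|g|}{L_1}\ln\frac{r^2}{T-t}-L|g|$.

The field $\Psi_s+\Delta\Psi$ is supported in $\overline B_{2r}\setminus B_r$ and is bounded by $Cr^{-4}$. By (\ref{fin2}), its total contribution is at most
\[
Cr^{-4}r^{\frac94}\int_0^{r^2}L|g|\,\tau^{-\frac18}d\tau\le L|g| .
\]
The boundary term at $s=T-r^2$ is at most $\|u\|_4\|\Psi\|_{4/3}\le L|g|\,r^{-1/4}r^{1/4}$.

Finally, (\ref{W}) gives $\|\nabla\Psi\|_2\le C\tau^{-3/4}$. The inertial term is therefore bounded by $|\kappa|\,\|u\|_4^2\|\nabla\Psi\|_2\le L|g|^2/\tau$. For small $g_0$, its time integral is at most $\frac{|g|}{2L_1}\ln\frac{r^2}{T-t}$.
\qed

\proofof{t1}
The statements on $T$, $x_T$ and $n$ follow from Section \ref{s6} and (\ref{fin1}), once the normalization is undone.

The bound in $L^{3,\infty}$ implies $\|u\|_p^p\le C(p)\|u\|_\infty^{p-3}$ for $3<p<\infty$, and $\|u\|_3^3\le C\ln(2+\|u\|_\infty)$. With (\ref{fin2}), this gives the upper bounds in (\ref{1p}) and (\ref{13}).

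For the lower bounds, let $L$ be as in Lemma \ref{lower}, with $L\ge1$. Put $L_2:=\exp(2L^2)$, and let $T-t<T/L_2$. By (\ref{W}), $|\Psi_r(x,t)|\le C(|x|^2+T-t)^{-1}$.

First take $r^2=L_2(T-t)$. Then $\io u\cdot\Psi_r\ge|g|$, while for $p\in(3,\infty]$ the $L^{p'}$ norm of $\Psi_r(\cdot,t)$ is at most $C(T-t)^{-1}r^{3/p'}$. H\"older's inequality gives the lower bound in (\ref{1p}).

Next take $r^2=T$. Then
\[
\io u\cdot\Psi_r\ge\frac{|g|}{2L}\ln\frac T{T-t},\qquad\|\Psi_r(\cdot,t)\|_{3/2}\le C\Big(\ln\frac T{T-t}\Big)^{\frac23}.
\]
Since $T\ge\lambda_0^2$, this gives the lower bound in (\ref{13}).

Finally, $\frac12\frac d{dt}\|u\|_2^2+\|\nabla u\|_2^2=\io n\,g\cdot u\le C\|u\|_\infty$, and the right-hand side is integrable over $(0,T)$ by (\ref{fin2}).
\qed

\proofof{t2}
We use \cite[Theorem 1.1]{WWX} in the following special case. Let $\Omega$ be convex, and suppose that along a sequence $\eps\searrow0$ the solutions exist on $(0,T')$, with $\nabla c_\eps$ and $u_\eps$ uniformly bounded. Then along a subsequence, $(n_\eps,u_\eps)$ converges uniformly in $\bom\times[0,T']$ and $\nabla c_\eps$ converges weakly-$*$ in $L^\infty$, and the limit is a classical solution of the problem with $\eps=0$.

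Every sequence $\eps\searrow0$ has a subsequence along which $T_\eps$ converges to some $T_0\in[\lambda_0^2,L\lambda_0^2]$ and the points $x_{T_\eps}$ converge. By (\ref{fin1}) and (\ref{fin2}), the above result applies for each $T'<T_0$. A diagonal argument yields a solution on $(0,T_0)$ for which $n$, $u$ and $\nabla c$ are bounded on $[0,T']$ for each $T'<T_0$. It inherits (\ref{1n})--(\ref{13}), because the constants there do not depend on $\eps$.

Solutions with these boundedness properties are unique. Indeed, let $(\tilde n,\tilde c,\tilde u)$ be the difference of two of them. Testing the elliptic equation with $\tilde c$ gives
\[
\|\tilde c\|_{W^{1,2}}\le C'(\|\tilde n\|_2+\|\tilde u\|_2),
\]
with $C'$ depending on $T'$ and on the two solutions. Testing the other two equations with $\tilde n$ and $\tilde u$ then gives
\[
\frac d{dt}\big(\|\tilde n\|_2^2+\|\tilde u\|_2^2\big)\le C'\big(\|\tilde n\|_2^2+\|\tilde u\|_2^2\big),
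\]
and Gronwall's lemma applies.

Since the limit solution becomes unbounded exactly at $T_0$, neither this solution nor $T_0$ depends on the subsequence. Hence the whole family converges.
\qed

\end{document}
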